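\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dto}{\dashrightarrow}
\numberwithin{equation}{section}

\title{Rational maps from products of K3 surfaces onto moduli spaces of sheaves}
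\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a projective $K3$ surface. We prove that, with finitely many exceptions up to birational equivalence, every fine moduli space of stable sheaves on $S$ is rationally dominated by a product of $K3$ surfaces derived equivalent to $S$. When $S$ is defined over a number field, we deduce that rational points are potentially dense on these moduli spaces, whether or not they carry a Lagrangian fibration.
\end{abstract}

\maketitle

\section{Introduction}

Varieties are complex unless a number field is mentioned, and $K3$ surfaces are projective. The algebraic Mukai lattice of a $K3$ surface $S$ is $\Lambda=\bZ\oplus\NS(S)\oplus\bZ$, with the pairing
$$\big((r,c,s),(r',c',s')\big)=c\cdot c'-rs'-r's.$$
To a primitive $v\in\Lambda$ with $v^2\ge2$ corresponds a moduli space $M(v)$ of stable sheaves or complexes. It is an irreducible symplectic manifold of dimension $v^2+2$, well defined up to birational equivalence.

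We call $v$ \emph{odd} if $(v,w)$ is odd for some $w\in\Lambda$. This holds for sheaves of odd rank or of odd Euler characteristic. It also holds whenever $M(v)$ is \emph{fine}, that is, $(v,\Lambda)=\bZ$.

Our main result is the following.

\begin{thm}\label{main}
For every $K3$ surface $S$ there is an integer $n_0$ with the following property. If $v$ is primitive and odd, and $\dim M(v)=2n\ge 2n_0$, then there is a dominant rational map
$$S_1\times\dots\times S_n\dto M(v),$$
where the $S_i$ are $K3$ surfaces derived equivalent to $S$.
\end{thm}

On a given $S$, the $M(v)$ of dimension less than $2n_0$ fall into finitely many birational classes.

Lin~\cite{Lin} proved that a rational image of $S^{[n]}$ of smaller dimension is rationally connected; see also Koll\'ar and Larsen~\cite{KL}. Theorem~\ref{main} concerns images of equal dimension, and shows that for products of $K3$ surfaces they are abundant. One may compare it with the theorem of King and Schofield~\cite{KS}, that a fine moduli space of bundles on a curve is birational to the product of the Jacobian with a projective space. One may also compare it with Voisin's surface decompositions~\cite{V2}, in which a symplectic manifold and a product of surfaces are only required to have a common generically finite cover.

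As far as we know, maps as in Theorem~\ref{main} were available only for Hilbert schemes, for certain Lagrangian fibrations (see for instance~\cite{Gong}), and for special cases of a map of Voisin recalled below. Here is an example of none of these kinds. Let $S$ be a double plane of Picard number one, and consider sheaves of rank $5$ with $c_1=0$ and large $c_2\equiv2 \pmod 5$. The primitive isotropic vectors of $\Lambda$ are the $\pm(a^2,abH,b^2)$, and their pairing with $v=(5,0,5-c_2)$ is never $0$ or $\pm1$. By~\cite{BM2}, no birational model of $M(v)$ is a Hilbert scheme of a $K3$ surface or a Lagrangian fibration.

Our application is arithmetic.

\begin{thm}\label{dense}
Let $S$ be a $K3$ surface defined over a number field. For all primitive odd $v$ of sufficiently large square, the rational points of $M(v)$ become Zariski dense after a finite extension of the ground field.
\end{thm}

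Campana's conjectures~\cite{Campana} predict this for every irreducible symplectic variety. Hassett and Tschinkel~\cite{HT} proved it for certain Hilbert schemes with an abelian fibration, and Amerik and Voisin~\cite{AV} for many varieties of lines on cubic fourfolds. Gong~\cite{Gong} recently proved it for all varieties of the known deformation types with a rational Lagrangian fibration. We use Gong's theorem in the proof of Theorem~\ref{dense}, but not in that of Theorem~\ref{main}.

The geometric construction behind both results is the following.

\begin{thm}\label{ext}
Let $w_1,w_2\in\Lambda$ satisfy $w_1^2\ge 2$, $w_2^2\ge2$ and $(w_1,w_2)=1$, and suppose that $v=w_1+w_2$ is primitive. Then there is a dominant and generically finite rational map
$$M(w_1)\times M(w_2)\dto M(v).$$
\end{thm}

Outside one elementary case, the map sends two general stable objects to their unique non-split extension. Its model is Voisin's map of degree six from the square of the variety of lines on a cubic fourfold to the Lehn--Lehn--Sorger--van Straten eightfold~\cite[Proposition 4.8]{V1}, which Chen~\cite{Chen} described by extensions. Li, Lin, Pertusi and Zhao~\cite{LLPZ} use extension maps to study moduli spaces attached to Fano threefolds. We prove stability of the extension by bounding the rank of a two-form, an idea which goes back to Mumford~\cite{Mumford} and was applied to sheaves on $K3$ surfaces by O'Grady~\cite{OG}.

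Section~\ref{remarks} recalls what we need about $M(v)$ and states a sharper form of Theorem~\ref{main}. Theorem~\ref{ext} is proved in Section~\ref{proofext}. In Section~\ref{proofmain} we show that a large odd vector can be split repeatedly until only relative Jacobians remain. Section~\ref{arith} contains the proof of Theorem~\ref{dense} and describes the cases that we leave open.

\section{Remarks on Mukai vectors}\label{remarks}

The lattice $\Lambda$ is even, of signature $(2,\rho)$, where $\rho$ is the Picard number of $S$. The isometries of $\Lambda$ which extend to Hodge isometries of $H^*(S,\bZ)$ form a subgroup $\Gamma\subset \mathrm{O}(\Lambda)$ of finite index. Let $\Stab^\dagger(S)$ be Bridgeland's component of the space of stability conditions.

\begin{thm}[Bridgeland~\cite{Br}, Bayer--Macr\`i~\cite{BM1,BM2}]\label{BM}
Let $v\in \Lambda$ be primitive, with $v^2\ge2$.
\begin{enumerate}[(i)]
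\item Every positive definite plane in $\Lambda_\bR$ is spanned by the real and imaginary parts of a vector $\Omega$ such that $(\Omega,\cdot)$ is a limit of central charges of elements of $\Stab^\dagger(S)$.
\item For $\sigma\in\Stab^\dagger(S)$ outside a locally finite union of walls, the $\sigma$-stable objects of class $v$ and fixed phase form a projective irreducible symplectic manifold $M_\sigma(v)$ of dimension $v^2+2$.
\item The birational class $M(v)$ of $M_\sigma(v)$ does not depend on $\sigma$. If $v$ is the class of a sheaf, it is the class of the moduli space of stable sheaves for a generic polarization. If a Hodge isometry $H^*(S,\bZ)\simeq H^*(S',\bZ)$ sends $v$ to $v'$, then $M(v)=M(v')$.
\end{enumerate}
\end{thm}

A \emph{frame} is a pair of isotropic vectors $e,f\in\Lambda$ with $(e,f)=-1$. It gives a decomposition $\Lambda=\bZ e\oplus N\oplus\bZ f$, in which we write $v=(r,c,s)$, and we call $r=-(v,f)$ the rank of $v$ in this frame. Every isotropic $f$ with $(f,\Lambda)=\bZ$ belongs to a frame. The lattices $N$ which occur have the same rank and determinant, so they fall into finitely many isomorphism classes.

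By the surjectivity of the period map and the derived Torelli theorem, the orthogonal complement of a frame in $H^*(S,\bZ)$ is $H^2(S',\bZ)$ for a $K3$ surface $S'$ derived equivalent to $S$, and $\NS(S')=N$. By (iii), we may regard $M(v)$ as the moduli space on $S'$ with Mukai vector $(r,c,s)$. In particular it is birational to a Hilbert scheme of $S'$ if $r=\pm1$.

Suppose that $v$ is primitive and has the form $(0,yD,t)$ in some frame, with $D^2>0$ and $|y|\ge2$. After changes of sign and reflections in $(-2)$-curves, $D$ is nef and $y\ge2$. Then $|yD|$ is a base point free system of curves of genus $g=v^2/2+1$ on $S'$. The moduli space $M(v)$ has a Lagrangian fibration over $|yD|$, whose fiber over a smooth curve $C$ is $\Pic^{t+g-1}(C)$. We call such an $M(v)$ a \emph{relative Jacobian}.

\begin{lem}\label{jac}
This relative Jacobian is rationally dominated by $(S')^g$.
\end{lem}

\begin{proof}
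Choose non-zero integers $a_1,\dots,a_g$ with sum $t+g-1$. General points $p_1,\dots,p_g$ of $S'$ lie on a unique $C\in|yD|$, and are general points of a general such curve. Send them to $\cO_C(\sum a_ip_i)$. The resulting map $C^g\to\Pic^{t+g-1}(C)$ is surjective, because its differential has the same rank as that of the Abel--Jacobi map.
\end{proof}

Call a primitive $v$ with $v^2\ge2$ \emph{good} if there is a dominant, generically finite rational map from a product of relative Jacobians to $M(v)$. This property is invariant under $\Gamma$. By Lemma~\ref{jac}, Theorem~\ref{main} follows from the next statement.

\begin{thm}\label{good}
Every primitive odd vector of sufficiently large square is good.
\end{thm}

Theorem~\ref{ext} will be used in the following way. Let $v$ be primitive, and let $u\in\Lambda$ satisfy
\begin{equation}\label{split}
u\equiv v \pmod{2\Lambda},\qquad u^2=v^2-4 .
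\end{equation}
Put $w_1=(v+u)/2$ and $w_2=(v-u)/2$. Then
\begin{equation}\label{squares}
(w_1,w_2)=1,\qquad w_1^2+w_2^2=v^2-2,\qquad w_1^2-w_2^2=(u,v).
\end{equation}
In particular $w_1$ and $w_2$ are primitive. If both are good, then so is $v$.

\section{Proof of Theorem~\ref{ext}}\label{proofext}

Write $\dim M(w_i)=2n_i$. Then $\dim M(v)=2n_1+2n_2$.

Suppose first that an isotropic $c\in\Lambda$ satisfies $(c,w_1)=0$ and $(c,w_2)=1$. The vector $c'=w_2-\frac12w_2^2\,c$ is isotropic, and $(c',c)=(c',w_1)=1$. In the frame $(c',-c)$, the vectors $w_2$ and $v$ have rank $1$. In the frame $(-c,c')$, which defines the same surface $S'$, the vector $w_1$ has rank $-1$. The union of subschemes $S'^{[n_1]}\times S'^{[n_2]}\dto S'^{[n_1+n_2]}$ then proves the theorem. By symmetry, we assume from now on that
\begin{equation}\label{noiso}
\text{no isotropic $c\in\Lambda$ satisfies } |(c,w_1)|+|(c,w_2)|=1 .
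\end{equation}

By the \emph{stable factors} of an object we mean the Jordan--H\"older factors of its Harder--Narasimhan factors, listed with multiplicity.

\begin{lem}\label{form}
Let $\sigma$ be generic for $w_1$ and $w_2$, and let $(E_1,E_2)$ be a very general point of $M_\sigma(w_1)\times M_\sigma(w_2)$. Let $G$ be an extension, in either order, of a shift of $E_1$ and a shift of $E_2$. Then the classes $c_1,\dots,c_k$ of the stable factors of $G$ satisfy
$$\sum_i(c_i^2+2)\ge v^2+2 .$$
\end{lem}

\begin{proof}
Let $T$ be a smooth variety and $\cF\in D^b(T\times S)$. The component of $\mathrm{ch}_2(\cF)$ in $H^0(T,\Omega^2_T)\otimes H^2(S,\cO_S)$ is a two-form $\eta_\cF$ on $T$. It is additive in exact triangles and compatible with pull-back. At a point $t$, it is obtained up to sign from the trace pairing on $\Ext^1(\cF_t,\cF_t)$ through the Kodaira--Spencer map; see~\cite[Chapter 10]{HL}. So its rank at $t$ is at most $\dim\Ext^1(\cF_t,\cF_t)$. For a universal family on $M_\sigma(w_i)$ it is Mukai's symplectic form $\eta_i$.

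Take $T$ \'etale over $M_\sigma(w_1)\times M_\sigma(w_2)$ and carrying the two universal families. These data are defined over a countable algebraically closed field, and we let $(E_1,E_2)$ come from a point $t\in T(\bC)$ which is generic over that field. The object $G$, its stable factors $F_i$ and the triangles relating them are defined over a finitely generated extension. They therefore spread out over a variety $T'$, smooth over $T$, with a point $t'$ above $t$. At $t'$ we obtain
$$\pm\eta_1\pm\eta_2=\sum_i\eta_{\cF_i}.$$
The left side has rank $v^2+2$. The $i$-th term on the right has rank at most $\dim\Ext^1(F_i,F_i)=c_i^2+2$.
\end{proof}

The plane $P=\bR w_1+\bR w_2$ is positive definite, so $P^\perp$ is negative definite. Let $\pi:\Lambda_\bR\to P$ be the orthogonal projection.

\begin{lem}\label{num}
Let $\varepsilon=\pm1$. Let $c_1,\dots,c_k\in\Lambda$ have non-zero projections $\pi(c_i)=\varepsilon\alpha_iw_1+\beta_iw_2$, where $\alpha_i,\beta_i\ge0$ and $\sum\alpha_i=\sum\beta_i=1$. Suppose that $\sum(c_i^2+2)\ge v^2+2$. Then either $k=2$ and $\{c_1,c_2\}=\{\varepsilon w_1,w_2\}$, or $k=1$, $\varepsilon=1$ and $c_1=v$.
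\end{lem}

\begin{proof}
Consider the integers
$$a_i=(c_i,\varepsilon w_1)=\alpha_iw_1^2+\varepsilon\beta_i,\qquad b_i=(c_i,w_2)=\beta_iw_2^2+\varepsilon\alpha_i,\qquad \delta_i=a_i+b_i-c_i^2 .$$
We have $\sum(a_i+b_i)=(\varepsilon w_1+w_2)^2=v^2-2+2\varepsilon$. So the hypothesis reads
\begin{equation}\label{deficit}
\sum_i(2-\delta_i)\ge4-2\varepsilon .
\end{equation}
Since $c_i^2\le\pi(c_i)^2=\alpha_ia_i+\beta_ib_i$, we also have
$$\delta_i\ge\theta_i:=(1-\alpha_i)a_i+(1-\beta_i)b_i,$$
with equality only if $c_i\in P$. If $k=1$, then $\theta_1=0$, and~\eqref{deficit} gives $\varepsilon=1$ and $c_1=v$. Let now $k\ge2$.

Suppose that $\varepsilon=1$. The integers $a_i$, $b_i$, $a_i'=w_1^2+1-a_i$ and $b_i'=w_2^2+1-b_i$ are positive, because $(\alpha_i,\beta_i)$ is neither $(0,0)$ nor $(1,1)$. Expanding shows that $\theta_i=\alpha_ia'_i+\beta_ib'_i$. Hence
$$2\theta_i=\big((1-\alpha_i)a_i+\alpha_ia'_i\big)+\big((1-\beta_i)b_i+\beta_ib'_i\big)\ge2 .$$
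As $a_i+a'_i\ge3$ and $b_i+b'_i\ge3$, equality forces $\alpha_i,\beta_i\in\{0,1\}$. Thus $\delta_i\ge2$, except that $\delta_i=1$ when $c_i$ is $w_1$ or $w_2$. By~\eqref{deficit} the exception occurs at least twice, which gives the assertion.

Suppose that $\varepsilon=-1$. If $\alpha_i=0$, then $a_i=-\beta_i$ is an integer, so $\beta_i=1$. Likewise $\beta_i=0$ implies $\alpha_i=1$. So if some $\alpha_i$ or $\beta_i$ equals $0$ or $1$, then $k=2$ and the two projections are $-w_1$ and $w_2$. In that case $\theta_1=\theta_2=-1$, and~\eqref{deficit} forces $c_1,c_2\in P$, as required.

Otherwise all $\alpha_i,\beta_i$ lie in $(0,1)$. Then $a_i$ and $b_i$ are integers greater than $-1$, and they are not both zero. So $\theta_i>0$ and $\delta_i\ge1$. By~\eqref{deficit}, at least six indices have $\delta_i=1$. At most four indices have $\max(\alpha_i,\beta_i)\ge\frac12$. Hence for some $i$ we have $1=\delta_i\ge\theta_i>\frac12(a_i+b_i)$. This gives $a_i+b_i=1$ and $c_i^2=0$, contrary to~\eqref{noiso}.
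\end{proof}

\begin{proof}[Proof of Theorem~\ref{ext}]
By Theorem~\ref{BM}, there are stability conditions $\sigma_j$, generic for $w_1$, $w_2$ and $v$, whose central charges $Z_j$ converge to a linear map $Z:\Lambda_\bR\to\bC$ with kernel $P^\perp$. Exchanging $w_1$ and $w_2$ if necessary, we assume that $Z(w_2)/Z(w_1)$ has positive imaginary part.

Let $\pi_j$ be the orthogonal projection to the positive plane defined by $Z_j$. The forms $2\pi_j(c)^2-c^2$ converge to a positive definite form. So the classes $c$ with $c^2\ge-2$ and $|Z_j(c)|\le|Z_j(w_1)|+|Z_j(w_2)|$ lie in a finite set independent of $j$. For large $j$ we deduce the following, for both signs $\varepsilon$: if $c^2\ge-2$ and $Z_j(c)$ lies in the parallelogram spanned by $Z_j(\varepsilon w_1)$ and $Z_j(w_2)$, then $\pi(c)$ lies in the closed parallelogram spanned by $\varepsilon w_1$ and $w_2$. Fix such a large $j$ and put $\sigma=\sigma_j$.

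Let $(E_1,E_2)$ be very general, with phases $\phi_1<\phi_2<\phi_1+1$. Consider a non-split triangle $A\to G\to A'$, where
$$(A,A')=(E_1,E_2)\ \text{ if }\varepsilon=1,\qquad (A,A')=(E_2,E_1[1])\ \text{ if }\varepsilon=-1 .$$
The stable factors of $G$ have phases between those of $A$ and $A'$. Their classes $c_i$ therefore project into the parallelogram above. Those with $\pi(c_i)=0$ have square $-2$ and contribute nothing in Lemma~\ref{form}. So Lemma~\ref{num} applies to the others, and shows in particular that they add up to the class of $G$. The classes with $\pi(c_i)=0$ then add up to zero. Their central charges are non-zero and lie in a strictly convex sector, so there are none.

Suppose that $G$ has two stable factors, of classes $\varepsilon w_1$ and $w_2$. The first step $F\to G$ of its Harder--Narasimhan filtration is stable and has the phase of $A'$. Since $\Hom(F,A)=0$, the composite $F\to A'$ is non-zero, hence an isomorphism. This splits the triangle, which is excluded. We conclude that $\varepsilon=1$ and that $G$ is stable.

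The case $\varepsilon=-1$ being impossible means that $\Hom(E_1,E_2)=0$. We also have $\Hom(E_2,E_1)=0$, and the two objects lie in a common heart. By Serre duality,
$$\dim\Ext^1(E_2,E_1)=(w_1,w_2)=1 .$$
We have just seen that the unique non-split extension is stable. Stability is open in families~\cite{Toda}, so this extension defines a rational map $M_\sigma(w_1)\times M_\sigma(w_2)\dto M_\sigma(v)$. It pulls Mukai's form back to $\eta_1+\eta_2$, which is non-degenerate. It is therefore generically \'etale.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

We prove Theorem~\ref{good} in three steps. We first treat vectors of fixed rank which satisfy a certain congruence, then vectors whose square is large compared with their rank, and finally all large odd vectors.

For each isomorphism class of lattices $N$ arising from a frame, fix a vector $H\in N$ with $H^2=2d>0$. Put $m=d+3$, and define positive rational numbers $x_0,\dots,x_m$ by
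$$x_0=1,\qquad x_{i+1}=x_i+\frac1{2dx_i}.$$
Fix a positive integer $B$ which is divisible by $4\det\Lambda$ and, for each of these finitely many $N$, by $d$ and by the numerators and denominators of $x_0,\dots,x_m$.

\subsection{Special vectors}

A primitive vector $(r,c,s)$ in a frame is \emph{special} if $r$ is prime to $B$ and $c\equiv x_mH\pmod{rN}$.

We use the following classical fact on positive forms in at least five variables; see for instance~\cite{JK}. Fix $l\ge5$ and a residue class in $(\bZ/\mu)^l$. If a sufficiently large integer is of the form $y_1^2+\dots+y_l^2$, with $(y_i)$ in this class, over every $\bZ_p$, then it is so over $\bZ$.

\begin{lem}\label{special}
For each $r$, every special vector of rank $r$ and sufficiently large square is good.
\end{lem}

\begin{proof}
After tensoring with a line bundle, $v=(r,xH,s)$ with $x\equiv x_m\pmod r$. Write $n(v)=v^2/2+1$, and choose $l\equiv n(v)\pmod d$ with $5\le l\le d+4$.

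Let $y_1,\dots,y_{l-1}$ be integers with $y_i\equiv1/(2dx_{m-i})\pmod r$. Put $x^{(i)}=x-y_1-\dots-y_i$, so that $x^{(i)}\equiv x_{m-i}\pmod r$. Starting from $v_0=v$, define
$$z_i=\Big(0,\;y_iH,\;\frac{2dx^{(i)}y_i-1}{r}\Big)\in\Lambda,\qquad v_i=v_{i-1}-z_i .$$
Then $(v_i,z_i)=1$ and $n(v_{i-1})=n(v_i)+dy_i^2+1$. Moreover $n(v_{l-1})\equiv dx_{m-l+1}^2+1\pmod r$. Hence, if we also require $y_l\equiv x_{m-l+1}\pmod r$, the equation
\begin{equation}\label{squaresum}
y_1^2+\dots+y_l^2=\frac{n(v)-l}{d}
\end{equation}
holds modulo $r$.

Fix a large prime $p_0$ not dividing $r$. Counting points shows that~\eqref{squaresum} has a solution modulo $p_0$ with no $y_i$ in $\{0,\pm1\}$, and we prescribe these residues as well. All prescribed residues are units, and $rp_0$ is odd. So~\eqref{squaresum} is solvable with these residues over $\bZ_p$ for $p\mid rp_0$, by Hensel's lemma. It is solvable over the other $\bZ_p$ since $l\ge4$. For large $n(v)$ we obtain an integral solution, and $|y_i|\ge2$ for all $i$. With this choice, the $M(z_i)$ are relative Jacobians, and $w=v_{l-1}$ has square $2dy_l^2$.

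Write $(x^{(l-1)}+y_l)/r=b/a$ in lowest terms, and put $f=(a^2,abH,db^2)$. One checks that $f^2=(f,w)=0$. As $a$ divides $r$, the integers $a^2$ and $db^2$ are coprime. So $f$ belongs to a frame contained in $\bZ\oplus\bZ H\oplus\bZ$. The orthogonal complement of the frame in this lattice is generated by a vector $H'$ of square $2d$, and in the new frame $w=(0,\pm y_lH',t)$ for some $t$. Thus $M(w)$ is a relative Jacobian. Applying Theorem~\ref{ext} to each sum $v_{i-1}=v_i+z_i$ shows that $v$ is good.
\end{proof}

\subsection{Halving the rank}

Choose a finite set $Q$ of primes $q>13$, with $q\nmid B$ and $q\equiv1\pmod4$, which represent all classes in $(\bZ/2B)^*$ that are $1$ modulo $4$. Let $\Pi$ be their product.

A residue $a\in\bF_q$ is \emph{admissible} if $a-4=\lambda^2\neq0$ for some $\lambda\in N/qN$. By Witt's cancellation theorem, this does not depend on the frame. We note that
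\begin{equation}\label{conic}
\text{every $a\in\bF_q$ is a sum $a_1+a_2$ of admissible residues with $a_1a_2\ne1$.}
\end{equation}
Indeed, let $h$ be a non-zero value of the form on $N/qN$, and look for $a_i=4+hy_i^2$. The equation $y_1^2+y_2^2=(a-8)/h$ has at least $q-1$ solutions, as $q\equiv1\pmod 4$. At most $4$ of them have $y_1y_2=0$, and at most $8$ have $a_1a_2=1$.

A primitive vector $v=(r,c,s)$ in a frame is \emph{admissible} if $v^2$ is admissible modulo every $q\in Q$, the rank $r$ is prime to $\Pi$, and one of the following holds:
\begin{enumerate}[(I)]
\item $r$ is prime to $B$;
\item $B$ divides $r$, and $s$ is odd.
\end{enumerate}

\begin{pro}\label{halve}
There is a constant $C$ such that, in every frame, each admissible vector of rank $r$ with $v^2\ge Cr^2$ is good.
\end{pro}

\begin{proof}
In case (I), choose $\kappa=\pm q\Pi$ with $q\in Q$ and $\kappa\equiv r\pmod{2B}$. In case (II), put $\kappa=2\Pi$. We look for a solution of~\eqref{split} of the form
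$$u=(\kappa,\lambda,t),\qquad t=\frac{\lambda^2-v^2+4}{2\kappa}=\frac{\frac12(\lambda^2-c^2)+rs+2}{\kappa}.$$

At the prime $2$ we require $\lambda\equiv c\pmod{4N}$. Then $\kappa t\equiv rs+2\pmod4$. In both cases it follows that $t$ is $2$-integral and $t\equiv s\pmod2$.

At $q\in Q$, choose $\bar\lambda\in N/qN$ with $\bar\lambda^2=v^2-4\ne0$. By Hensel's lemma, $\bar\lambda$ has a lift modulo $q^3$ for which $t$ is $q$-integral and has any prescribed residue. Since $(u,v)=\lambda\cdot c-\kappa s-rt$ and $q\nmid r$, we can thus prescribe $(u,v)$ modulo $q$. By~\eqref{squares} and~\eqref{conic}, we can make both $w_1^2$ and $w_2^2$ admissible modulo $q$.

These conditions fix $\lambda$ modulo $4\Pi^3$, and they imply~\eqref{split}. The ranks $r_1=(r+\kappa)/2$ and $r_2=(r-\kappa)/2$ of $w_1$ and $w_2$ are prime to $\Pi$. In case (II) both are prime to $B$, because every prime factor of $B$ divides $r/2$. In case (I), $r_1$ is prime to $B$ and $B$ divides $r_2$. In that case the middle component $(c-\lambda)/2$ of $w_2$ lies in $2N$, so $(w_1,w_2)=1$ forces the last component of $w_2$ to be odd. Thus $w_1$ and $w_2$ are admissible. Their types are (I), (II) in case (I), and (I), (I) in case (II).

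To control their size, we use the identity
$$2r\kappa\,(u,v)=(r^2+\kappa^2)v^2-4r^2-(r\lambda-\kappa c)^2 .$$
For $v^2\ge4$, the right side vanishes at some $\lambda_0\in N_\bR$ such that $r\lambda_0-\kappa c$ is a real multiple of $H$, of size $O(|r|\sqrt{v^2})$. If $\lambda$ is prescribed modulo $\mu$, we can take $\lambda-\lambda_0=O(\mu)$. Then
\begin{equation}\label{size}
(u,v)=O\big(|r|\mu\sqrt{v^2}+|r|\mu^2\big),
\end{equation}
with constants depending only on the data fixed above.

Suppose first that $r$ is fixed. We can require in addition that each $w_i$ of type (I) be special. This is a congruence on $\lambda$ modulo $r_i$, and the ranks concerned are prime to $2\Pi$ and to each other. By~\eqref{size} and~\eqref{squares}, both $w_i^2$ tend to infinity with $v^2$. Lemma~\ref{special} now shows that vectors of type (II), of any fixed rank and of large square, are good. The same then follows for type (I).

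Let $R$ be four times the largest possible value of $|\kappa|$. Choose $C$ so that the proposition holds for $|r|\le R$. By~\eqref{size} with $\mu=4\Pi^3$, we may increase $C$ so that $v^2\ge Cr^2$ allows a choice of $u$ with $w_i^2\ge\frac25v^2$ for both $i$. If $|r|>R$, then $|r_i|\le\frac58|r|$, hence $w_i^2\ge\frac25Cr^2\ge Cr_i^2$. We conclude by induction on $|r|$.
\end{proof}

\subsection{Integral points on a hyperboloid}

Let $\cH=\{\xi\in\Lambda_\bR:\xi^2=1\}$, and write $\hat u=u/\sqrt{u^2}\in\cH$ when $u^2>0$. Put $\bG=\SO(\Lambda_\bQ)$. The identity component $\bG(\bR)^+$ acts transitively on $\cH$. Let $\Gamma(\mu)\subset\Gamma\cap \bG(\bR)^+$ be the subgroup acting trivially on $\Lambda/\mu\Lambda$. Each of its orbits on the real isotropic lines is dense~\cite[Lemma 8.5]{Mostow}.

\begin{lem}\label{cusps}
Let $f\in\Lambda$ be non-zero and isotropic, and let $\nu\in\Lambda_\bR$. The $\xi\in\cH$ such that $(\nu+\xi,\gamma f)=0$ for some $\gamma\in\Gamma(\mu)$ are dense in $\{\xi\in\cH:(\nu+\xi)^2>0\}$.
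\end{lem}

\begin{proof}
Given $\xi$ in the latter set, choose a real isotropic $f'\neq0$ orthogonal to $\nu+\xi$. As $f'$ is not proportional to $\xi$, the function $(\nu+\cdot\,,f')$ on $\cH$ has non-zero differential at $\xi$. So it still has a zero near $\xi$ when $f'$ is replaced by a nearby real multiple of some $\gamma f$.
\end{proof}

\begin{lem}\label{compact}
There is a compact subset of $\cH$ which meets $\Gamma\hat v$ for every $v\in\Lambda$ with $v^2>0$.
\end{lem}

\begin{proof}
For $\rho=1$ this is the reduction theory of indefinite binary forms. Let $\rho\ge2$. By Dani and Margulis~\cite{DM}, some compact subset of $\Gamma(1)\backslash\bG(\bR)^+$ meets every trajectory $(h_tg)_{t\in \bR}$, where $g$ is arbitrary and $h_t$ is a unipotent one-parameter group contained in no proper parabolic $\bQ$-subgroup. So it is enough to find such a group which fixes $v$.

Take $h_t=\exp(t\,e\wedge y)$, where $e,y\in v^\perp$ are real and orthogonal, $e\ne0$ is isotropic, and $y^2<0$. The operator $(e\wedge y)^2$ sends $z$ to a non-zero constant times $(z,e)e$. So every invariant totally isotropic subspace is orthogonal to $e$. For very general $e$, the only rational vectors orthogonal to $e$ are the multiples of $v$. Then $h_t$ preserves no non-zero rational totally isotropic subspace.
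\end{proof}

\begin{lem}\label{duke}
Let $u_j\in\Lambda$ have rank $1$ in a fixed frame, with $u_j^2\to+\infty$. Let $\mu\ge1$, and let $U\subset\cH$ be open and non-empty. For infinitely many $j$ there is $u\in\Lambda$ with
$$u\equiv u_j\pmod{\mu\Lambda},\qquad u^2=u_j^2,\qquad \hat u\in U.$$
\end{lem}

\begin{proof}
Put $a_j=u_j^2$. We may pass to subsequences, and move $U$ by $\Gamma(\mu)$.

Suppose that $\rho\ge2$. By Lemma~\ref{cusps} with $\nu=0$, we may assume that $U$ contains a point $(0,\lambda_0,t_0)$. We may also assume that $\lambda_0$ is not proportional to a rational vector, so that $\lambda_0\cdot\mu N$ is dense in $\bR$. Write $u_j=(1,\lambda_j,t_j)$. For $\lambda\equiv\lambda_j\pmod{\mu N}$, the vector $u=(1,\lambda,\frac12(\lambda^2-a_j))$ satisfies the first two conditions. If $\lambda=\sqrt{a_j}\lambda_0+\zeta$, then
$$\hat u=\Big(\frac1{\sqrt{a_j}},\ \lambda_0+\frac{\zeta}{\sqrt{a_j}},\ \lambda_0\cdot\zeta+\frac{\zeta^2}{2\sqrt{a_j}}\Big).$$
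Given any accuracy, we can choose $\zeta$ bounded independently of $j$, with $\lambda_0\cdot\zeta$ that close to $t_0$. Then $\hat u\in U$ for large $j$.

Suppose that $\rho=1$, so that $\bG\simeq\mathrm{PGL}_2$. The stabilizer $\bT_j$ of $u_j$ is a maximal torus. Assume first that all $\bT_j$ are split, that is, each $u_j$ is orthogonal to a rational isotropic line. There are finitely many such lines modulo $\Gamma(\mu)$. After moving the $u_j$ by $\Gamma(\mu)$, we may assume that they are all orthogonal to the same non-zero isotropic $f\in\Lambda$. The points $(u_j+k\mu f)/\sqrt{a_j}$, $k\in\bZ$, then become dense in one of the two lines which form $\cH\cap f^\perp$. The ruling of $\cH$ containing this line is parametrized by the real isotropic lines. So one of its $\Gamma(\mu)$-translates meets $U$, which settles this case.

Assume finally that all $\bT_j$ are anisotropic. Fix $\xi_0\in\cH$, and choose $g_j\in\bG(\bR)^+$ with $g_j\xi_0=\hat u_j$. Let $\mathfrak m_j$ be the natural probability measure on
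$$\bT_j(\bQ)\backslash\bT_j(\bA)\,g_j\subset\bG(\bQ)\backslash\bG(\bA).$$
Since $u_j$ is primitive, the discriminant of this toral set is comparable to $a_j$, and tends to infinity. Duke's theorem~\cite{Duke}, in the adelic form of~\cite[Theorem 4.6]{ELMV}, says that every weak limit $\mathfrak m$ of the $\mathfrak m_j$ is a probability measure invariant under the image $G^+$ of $\mathrm{SL}_2(\bA)$.

Let $K\subset\bG(\bA_f)$ be the group which preserves $\Lambda\otimes\hat\bZ$ and acts trivially modulo $\mu$. The quotient $\Delta=\bG(\bA)/\bG(\bQ)G^+K$ is a finite abelian group. The image of $\mathfrak m_j$ in $\Delta$ is the uniform measure on a subgroup, because $g_j\in G^+$. Hence $\mathfrak m$ gives positive mass to the fiber $X_0$ over the identity of $\Delta$. By strong approximation, $\bG(\bR)^+$ acts transitively on $X_0/K$. So $\mathfrak m$ gives positive mass to the image of the open set $U'K$, where $U'=\{g\in\bG(\bR)^+:g\xi_0\in U\}$. For infinitely many $j$ we therefore find $\gamma\in\bG(\bQ)$ and $\tau\in\bT_j(\bA)$ with $\gamma\tau g_j\in U'K$. The vector $u=\gamma u_j$ lies in $Ku_j$ at the finite places, and $\hat u\in U$.
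\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{good}]
Suppose that there are primitive odd vectors $v_j$, none of them good, with $v_j^2\to\infty$. We pass to subsequences freely. By Lemma~\ref{compact}, we may assume that $\hat v_j$ converges to some $\nu\in\cH$.

The lattice $\Lambda$ is generated by finitely many of the isotropic vectors $(0,0,1)$ and $(1,D,D^2/2)$, each of which belongs to a frame. Since the $v_j$ are odd, we may assume that $v_j=(r_j,c_j,s_j)$ has odd rank in a fixed frame. Then
$$u'_j=(1,c_j,r_js_j+2)$$
satisfies~\eqref{split} for $v_j$. Put $\mu=2B\Pi$, and assume that $v_j$ and $u_j'$ are constant modulo $\mu$.

We first adjust the residues at $q\in Q$. Write $v_j^2-2=a_1+a_2$ in $\bF_q$ as in~\eqref{conic}. The matrix
$$\begin{pmatrix}v_j^2-4&a_1-a_2\\a_1-a_2&v_j^2\end{pmatrix}$$
has determinant $4(a_1a_2-1)\ne0$. As $\Lambda/q\Lambda$ is non-degenerate of dimension at least $3$, it contains a pair $(\bar u,\bar v)$ with this Gram matrix. The spinor kernel $\Omega_q\subset \SO(\Lambda/q\Lambda)$ is transitive on the vectors of a given non-zero square. The full orthogonal group is transitive on the non-zero isotropic vectors, and at most one of $\bar u,\bar v$ is isotropic. After moving the pair, we may therefore assume that $\bar u\in\Omega_qu'_j$ and $\bar v\in\Omega_qv_j$. So $(\gamma_qu'_j,v_j)=a_1-a_2$ for some $\gamma_q\in\Omega_q$.

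By strong approximation for the spin group, some $\gamma\in\Gamma(2)$ reduces to $\gamma_q$ for every $q\in Q$. Put $u_j=\gamma u'_j$. These vectors satisfy~\eqref{split}, and they have rank $1$ in a fixed frame. By~\eqref{squares}, the vectors
$$w^0_{1,j}=\tfrac12(v_j+u_j),\qquad w^0_{2,j}=\tfrac12(v_j-u_j)$$
have admissible squares modulo every $q\in Q$. Their residues modulo $B\Pi$ do not depend on $j$.

Since $(w^0_{1,j},w^0_{2,j})=1$ and $\Lambda$ is generated by isotropic vectors, for each prime $p$ some isotropic vector pairs with $w^0_{i,j}$ to a unit modulo $p$. By weak approximation on the quadric of isotropic lines, there is a primitive isotropic $f_i\in\Lambda$ with $(f_i,w^0_{i,j})$ prime to $B\Pi$. The index of $(f_i,\Lambda)$ in $\bZ$ divides $\det\Lambda$, hence divides $B$. So $(f_i,\Lambda)=\bZ$.

For $\xi\in\cH$ put $\omega_1=\frac12(\nu+\xi)$ and $\omega_2=\frac12(\nu-\xi)$. Both have positive square on the non-empty open set where $|(\xi,\nu)|<1$. For $i=1,2$, consider the points of this set such that
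\begin{equation}\label{high}
\omega_i^2>C\,(\omega_i,\gamma_if_i)^2\quad\text{for some }\gamma_i\in\Gamma(\mu).
\end{equation}
They form an open subset, which is dense by Lemma~\ref{cusps} applied to $\pm\nu$. So we can fix $\gamma_1,\gamma_2$ and a non-empty, relatively compact open set $U\subset\cH$, on whose closure both inequalities~\eqref{high} hold.

Apply Lemma~\ref{duke}. For infinitely many $j$ we get a solution $u\equiv u_j\pmod{\mu\Lambda}$ of~\eqref{split} for $v_j$, with $\hat u\in U$. The corresponding vectors $w_i$ are congruent to $w^0_{i,j}$ modulo $B\Pi$. In a frame whose second vector is $\gamma_if_i$, the vector $w_i$ has rank $-(w_i,\gamma_if_i)$, which is prime to $B\Pi$. So $w_i$ is admissible of type (I). By~\eqref{high}, we have $w_i^2\ge C(w_i,\gamma_if_i)^2$ when $j$ is large. Proposition~\ref{halve} shows that $w_1$ and $w_2$ are good. Hence $v_j$ is good, a contradiction.
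\end{proof}

\section{Potential density of rational points on $M(v)$}\label{arith}

We use the following result.

\begin{thm}[Gong {\cite[Theorem 1.3]{Gong}}]\label{gong}
Let $X$ be a variety of $K3^{[g]}$-type over a number field, with $g\ge2$. If $X$ has a rational Lagrangian fibration over a finite extension, then its rational points are potentially dense.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{dense}]
Represent $M(v)$ by a moduli space $M$ of stable sheaves on $S$, defined over $\overline\bQ$. By Theorem~\ref{good}, there is a dominant rational map $J_1\times\dots\times J_k\dto M_\bC$, where each $J_i$ is a projective manifold of $K3^{[g_i]}$-type with a Lagrangian fibration, and $g_i\ge2$. Spread the $J_i$, their fibrations and this map out over a $\overline\bQ$-variety, and specialize at a general closed point. We obtain a dominant rational map of the same kind to $M$, defined over a number field. By Theorem~\ref{gong}, rational points are dense in its source after a finite extension. Their images are dense in $M$.
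\end{proof}

\begin{rem}
Our method gives nothing when $v$ is not odd. In that case $(w_1,w_2)=(v,w_2)-w_2^2$ is even for every decomposition $v=w_1+w_2$, so Theorem~\ref{ext} never applies. We do not know whether Theorem~\ref{main} holds for such $v$. Nor do we know whether the restriction on the dimension is necessary, and the proof gives no explicit value for $n_0$.
\end{rem}

\begin{thebibliography}{ELMV11}

\bibitem[AV08]{AV} E. Amerik and C. Voisin, \emph{Potential density of rational points on the variety of lines of a cubic fourfold}, Duke Math. J. 145 (2008).

\bibitem[BM14a]{BM1} A. Bayer and E. Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).

\bibitem[BM14b]{BM2} A. Bayer and E. Macr\`i, \emph{MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent. Math. 198 (2014).

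\bibitem[Bri08]{Br} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem[Cam04]{Campana} F. Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier 54 (2004).

\bibitem[Che18]{Chen} H. Chen, \emph{The Voisin map via families of extensions}, arXiv:1806.05771.

\bibitem[DM91]{DM} S. G. Dani and G. A. Margulis, \emph{Asymptotic behaviour of trajectories of unipotent flows on homogeneous spaces}, Proc. Indian Acad. Sci. Math. Sci. 101 (1991).

\bibitem[Duk88]{Duke} W. Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. 92 (1988).

\bibitem[ELMV11]{ELMV} M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. 173 (2011).

\bibitem[Gon26]{Gong} T. Gong, \emph{On potential density of rational points on hyperk\"ahler varieties}, arXiv:2611.00311.

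\bibitem[HT00]{HT} B. Hassett and Yu. Tschinkel, \emph{Abelian fibrations and rational points on symmetric products}, Internat. J. Math. 11 (2000).

\bibitem[HL10]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem[JK94]{JK} M. J\"ochner and Y. Kitaoka, \emph{Representations of positive definite quadratic forms with congruence and primitive conditions}, J. Number Theory 48 (1994).

\bibitem[KS99]{KS} A. King and A. Schofield, \emph{Rationality of moduli of vector bundles on curves}, Indag. Math. 10 (1999).

\bibitem[KL09]{KL} J. Koll\'ar and M. Larsen, \emph{Quotients of Calabi--Yau varieties}, in Algebra, arithmetic, and geometry, Vol. II, Progr. Math. 270, 2009.

\bibitem[LLPZ24]{LLPZ} C. Li, Y. Lin, L. Pertusi and X. Zhao, \emph{Higher dimensional moduli spaces on Kuznetsov components of Fano threefolds}, arXiv:2406.09124.

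\bibitem[Lin13]{Lin} H.-Y. Lin, \emph{Rational maps from punctual Hilbert schemes of K3 surfaces}, arXiv preprint, November 2013.

\bibitem[Mos73]{Mostow} G. D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies 78, 1973.

\bibitem[Mum68]{Mumford} D. Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1968).

\bibitem[O'G13]{OG} K. G. O'Grady, \emph{Moduli of sheaves and the Chow group of K3 surfaces}, J. Math. Pures Appl. 100 (2013).

\bibitem[Tod08]{Toda} Y. Toda, \emph{Moduli stacks and invariants of semistable objects on K3 surfaces}, Adv. Math. 217 (2008).

\bibitem[Voi16]{V1} C. Voisin, \emph{Remarks and questions on coisotropic subvarieties and $0$-cycles of hyper-K\"ahler varieties}, in K3 surfaces and their moduli, Progr. Math. 315, 2016.

\bibitem[Voi22]{V2} C. Voisin, \emph{Triangle varieties and surface decomposition of hyper-K\"ahler manifolds}, in Recent developments in algebraic geometry, London Math. Soc. Lecture Note Ser. 478, 2022.

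\end{thebibliography}

\end{document}
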